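\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CAT}{\mathrm{CAT}(0)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{CAT(0) tubular groups are biautomatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
Let $G$ be a tubular group, that is, the fundamental group of a finite graph of groups with vertex groups $\Z^2$ and edge groups $\Z$. We prove that if $G$ is $\CAT$, then it is biautomatic. Our normal forms follow paths that obey a quantised law of refraction. We show that these paths depend on their endpoints with exponential decay, and we use this to round them to a regular language. In particular, Wise's non-Hopfian $\CAT$ group is biautomatic.
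\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A \emph{tubular group} is the fundamental group of a finite graph of groups whose vertex groups are isomorphic to $\Z^2$ and whose edge groups are isomorphic to $\Z$. A group is $\CAT$ if it acts properly and cocompactly by isometries on a $\CAT$ space. An example with both properties is \emph{Wise's group}
\[
\langle a,b,s,t\mid ab=ba,\ s^{-1}as=(ab)^2,\ t^{-1}bt=(ab)^2\rangle,
\]
which is not Hopfian \cite{W1}.

Let $G$ be a group with a word metric $d$, and let $A$ be a finite alphabet whose letters represent elements generating $G$. For a word $v$ over $A$, we write $\overline v$ for the element it represents, and $v(i)$ for its prefix of length $i$, or for $v$ if $v$ is shorter than $i$. The group $G$ is \emph{biautomatic} if for some $A$ there are a regular language $\mathcal L$ over $A$ and a constant $C$ with the following properties \cite[\S2.5]{E}.
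\begin{enumerate}[(i)]
\item Every element of $G$ equals $\overline v$ for some $v\in\mathcal L$.
\item If $v,v'\in \mathcal L$ and $d(\overline v,\overline{v'})\leq 1$, then $d(\overline{v(i)},\overline{v'(i)})\leq C$ for all $i$.
\item If $v,v'\in\mathcal L$ and $\overline{v'}=s\overline v$ for a generator $s$, then $d(s\overline{v(i)},\overline{v'(i)})\leq C$ for all $i$.
\end{enumerate}
Without (iii), this is the definition of an \emph{automatic} group.

We answer the following two questions.

\begin{question}
\label{q:1}
Is Wise's group biautomatic?
\end{question}

\begin{question}
\label{q:2}
Are all $\CAT$ tubular groups biautomatic?
\end{question}

Wise's group was claimed to be automatic in \cite{W1}, but the argument was incorrect, and already its automaticity is recorded as open in \cite{El1}, \cite{El2} and \cite[\S1.1]{Ca}. Elder proved that it is almost convex \cite{El1}, and that over a natural generating set it has no geodesic automatic structure \cite{El2}.

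Question~\ref{q:2} cannot be settled by a general theorem on $\CAT$ groups, since these need not be biautomatic \cite{LM}. Positive results are available for cube complexes \cite{NR}, for $2$-complexes modelled on Euclidean reflection tilings \cite{GS1,GS2}, and for systolic complexes and their generalisations \cite{JS,Oy}. However, cocompactly cubulated tubular groups are virtually special \cite{W2}, which excludes Wise's group. Moreover, the relations of Wise's group force the angle between $a$ and $b$ to be $\arccos(-\frac78)$, which is not a rational multiple of $\pi$.

Our main theorem makes no assumption on the angles.

\begin{thm}
\label{thm:main}
Every $\CAT$ tubular group is biautomatic.
\end{thm}

\begin{cor}
\label{cor:wise}
Wise's group is biautomatic. In particular, a biautomatic group need not be Hopfian.
\end{cor}

Some hypothesis is needed in Theorem~\ref{thm:main}, since there are tubular groups with superquadratic Dehn function \cite{BB}. We do not decide here which of the tubular groups that are not $\CAT$ are biautomatic.

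Let us describe the normal forms. A tubular group acts on a tree of planes, joined along lines. A geodesic leaves each line at the angle at which it arrived, so in general it takes infinitely many directions, and a finite automaton cannot follow it. We round the outgoing angle to one of finitely many values. The resulting \emph{refracted path} passes a perturbation of its initial point forward along the directions at which the rounding jumps. It passes a perturbation of its terminal point backward along the rounded directions. We choose these two families of directions so that both kinds of perturbation decay exponentially. To do so, we approximate all the angles between the lines by multiples of $\frac\pi N$, and then push each direction slightly away from its line.

The points where a refracted path crosses the lines have unbounded denominators, and rounding them carelessly makes nearby paths drift apart in time. We round them instead by minimising the duration plus a local penalty. The exponential decay keeps the minimisers near the refracted path, and minimality keeps them synchronised.

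\medskip

\noindent\textbf{Organisation.} Section~\ref{sec:prel} describes the tree of planes. We choose the directions in Section~\ref{sec:dir}, study refracted paths in Section~\ref{sec:refr}, and round them in Section~\ref{sec:mark}. We show that the rounded paths form a regular language in Section~\ref{sec:reg}, and that they fellow travel in Section~\ref{sec:fellow}, which ends with the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}
\label{sec:prel}

Let $G$ be a $\CAT$ tubular group. Since $\Z^2$ is biautomatic, we assume that the underlying graph has an edge. By the Flat Torus Theorem \cite[II.7.1]{BH}, on each vertex group $H$ the squared translation length is the restriction of a positive definite quadratic form on $H\otimes\R$. The two images of the generator of an edge group are conjugate, so they have the same length. These equalities are linear equations with integer coefficients on the forms, and positive definiteness is an open condition. We can thus choose positive definite forms with \emph{rational} coefficients satisfying the same equalities, and we fix such forms.

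For each vertex group take the flat torus $(H\otimes\R)/H$, based at $0$. For each edge attach a flat cylinder $S^1\times[0,1]$, by local isometries, along the two corresponding closed geodesics, so that a segment $\{*\}\times[0,1]$ joins the basepoints. Let $X$ be the universal cover of this space, with its path metric $d$. The group $G$ acts on $X$ freely and cocompactly.

The lifts of the tori, of the cylinders and of the basepoints are \emph{planes}, \emph{strips} and \emph{integer points}. By a \emph{line} we always mean a boundary line of a strip, considered as a subset of its plane. Each line contains integer points, and the lines in a plane have finitely many directions. Two points on opposite sides of a strip \emph{face} each other if they are the ends of a segment perpendicular to its boundary. A vector in a plane is \emph{rational} if it lies in $H\otimes\Q$, and a direction is rational if it contains a rational vector. Since the forms are rational, the reflections in a line and in its perpendicular preserve rational directions.

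The planes and strips are arranged in a tree. Thus points $x,y$ lying in planes determine a \emph{gallery}: the shortest sequence of planes $F_0\ni x,F_1,\ldots,F_n\ni y$ in which consecutive planes are joined by strips. The $k$th strip has boundary lines $\ell_k^-\subset F_{k-1}$ and $\ell^+_k\subset F_k$. Identifying facing points, we treat them as one line $\ell_k$, with a unit tangent vector $e_k$. A plane $F_k$, where $0<k<n$, is a \emph{corner} if $\ell_k$ and $\ell_{k+1}$ are not parallel. Their intersection point is then its \emph{apex}. Otherwise $F_k$ is \emph{straight}. This includes the case where $\ell_k^+=\ell_{k+1}^-$.

All our paths are parametrised by time, starting at $0$, and stay at their terminal point after their \emph{duration} has elapsed. Two paths \emph{$K$-fellow travel} if their durations differ by at most $K$ and at each time they are at distance at most $K$. By \emph{bounded} we mean bounded independently of the gallery and of the endpoints.

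We say that a vector $\xi$ \emph{supports} a vector $v$ if $|\xi|\leq 1$ and $\ip\xi v=|v|$. For $v\neq 0$ this means $\xi=v/|v|$. By $\partial g(z)$ we denote the set of subgradients of a convex function $g$ at $z$. If $g$ is defined on a plane containing a line $\ell$ with unit tangent $e$, then by \cite[Thm~23.9]{Ro} we have
\begin{equation}
\label{eq:restr}
\partial(g|_\ell)(q)=\{\ip\xi e : \xi\in\partial g(q)\}\qquad\text{for }q\in \ell.
\end{equation}

\begin{lemma}
\label{lem:convex}
Let $\ell$ be a line with unit tangent $e$ in a plane $F$, and let $f\colon\ell\to\R$ be convex and piecewise linear, with all derivatives in $(-1,1)$. Then
\[
g(z)=\min_{q\in\ell}\big(f(q)+|z-q|\big)
\]
is a convex function on $F$. The minimum is attained at a unique point $\Phi(z)$, and $\Phi(z)=z$ for $z\in\ell$. For $q\in \ell$, the set
\[
\{\xi : \xi\text{ supports }z-q\text{ and }\ip\xi e\in\partial f(q)\}
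\]
equals $\partial g(z)$ if $q=\Phi(z)$, and is empty otherwise.
\end{lemma}

\begin{proof}
The function $f(q)+|z-q|$ is jointly convex, and tends to infinity with $q$. For $z\notin\ell$ it is strictly convex in $q$, and for $z\in\ell$ its only minimum is at $q=z$. This gives the first assertions. Fix an origin in $F$. A vector $\xi$ lies in the displayed set if and only if $q$ minimises $f-\ip\xi\cdot$ and $z-q$ minimises $|\cdot|-\ip\xi\cdot$. Equivalently, $(q,z)$ minimises $f(q')+|z'-q'|-\ip\xi{z'}$ over $(q',z')\in\ell\times F$. This says that $q=\Phi(z)$ and that $z$ minimises $g-\ip\xi\cdot$.
\end{proof}

\section{Directions}
\label{sec:dir}

Let $\ell$ be a line with unit tangent $e$, and let $u\neq 0$ be a vector in the same plane. The \emph{$\ell$-slope} of $u$ is $\ip ue/|u|$, the cosine of the angle between $u$ and $e$. We denote the sine of this angle by $\sin(u,\ell)$. Note that the projection from $\ell$ to $\ell'$ along $u$ multiplies lengths by $\sin(u,\ell)/\sin(u,\ell')$.

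We will assign to each line $\ell$ numbers
\[
-1<a_0<c_1<a_1<\cdots<c_m<a_m<1,
\]
with $a_{m-j}=-a_j$ and $c_{m+1-j}=-c_j$. The directions of $\ell$-slope $a_j$ are \emph{outgoing} for $\ell$, and those of $\ell$-slope $c_j$ are \emph{thresholds} for $\ell$. These notions do not depend on the orientation of $\ell$. We write $I_0=[-1,c_1)$, $I_m=(c_m,1]$, and $I_j=(c_j,c_{j+1})$ for $0<j<m$. The data of a line $\ell'$ are denoted with primes.

\begin{prop}
\label{prop:dir}
There are $m$, a constant $0<\lambda<1$, positive weights $w_j=w_{m-j}$ and $w^*_j=w^*_{m+1-j}$, and a $G$-invariant assignment as above, constant on parallel lines in each plane, such that all outgoing directions and thresholds are rational, and the following hold for any non-parallel oriented lines $\ell,\ell'$ in a common plane.
\begin{enumerate}[(i)]
\item If $u$ has $\ell$-slope $a_j$, then its $\ell'$-slope lies in some $I'_i$, and
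\[
w_j\sin(u,\ell')\leq\lambda\, w_i\sin(u,\ell).
\]
\item If $u$ has $\ell'$-slope $c'_i$, then its $\ell$-slope lies in some $(a_{j-1},a_j)$, and
\[
w^*_i\sin(u,\ell)\leq\lambda\, w^*_j\sin(u,\ell').
\]
\item The direction of $\ell'$, and each outgoing direction or threshold for $\ell'$ that is not parallel to $\ell$, has $\ell$-slope in $(a_0,a_m)$.
\end{enumerate}
\end{prop}

\begin{proof}
There are finitely many angles $\varphi\in(0,\pi)$ between non-parallel oriented lines in a common plane. Choose $0<\tau\leq 1$ with $|\cos\varphi|\leq 1-\tau$ for all of them. By Dirichlet's simultaneous approximation theorem, there are arbitrarily large $N$ such that, for $\delta=\frac\pi N$, each $\varphi$ is within $\frac{\tau\delta}{20}$ of a multiple of $\delta$. We fix such an $N$ with $\delta<1$ and $\delta<\varphi$ for all $\varphi$. Let $\eta=\frac\delta{10}$.

\smallskip
\noindent\textbf{Step 1: the main directions.} Let $\ell$ have unit tangent $e$, and let $\mathbf n$ be either of its unit normals. For $\theta\in[0,\pi]\cap\frac\delta2\Z$ put
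\[
u_\theta=(\cos\theta)e+(\sin\theta)\mathbf n+\eta\mathbf n,\qquad w(\theta)=\ip{u_\theta}{\mathbf n}=\sin\theta+\eta.
\]
The angle between $u_\theta$ and $e$ differs from $\theta$ by at most $\arcsin\eta<\frac\delta8$. We declare $u_\theta$ to be outgoing if $\theta\in\delta\Z$, and a threshold otherwise. The two kinds alternate. The weight ($w_j$ or $w_j^*$) of the corresponding index is $w(\theta)$.

Let $\ell'$ be a line in the same plane not parallel to $\ell$, with unit tangent $e'$ and normal $\mathbf n'$. Let $u=u_\theta$. The angle $\psi$ between the unit vector $u-\eta \mathbf n$ and $e'$ is within $\frac{\tau\delta}{20}=\frac{\tau\eta}2$ of some $\theta'\in[0,\pi]$ with $\theta'\equiv\pm\theta\equiv\theta \pmod\delta$. Hence the angle between $u$ and $e'$ is within $\frac\delta4$ of $\theta'$. It therefore lies strictly between the angles that $u'_{\theta'-\delta/2}$ and $u'_{\theta'+\delta/2}$ make with $e'$. (For $\theta'=0$ or $\pi$, only one of these two conditions is present.) Furthermore,
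\[
|\ip u{\mathbf n'}|\leq\sin\psi+\eta|\ip{\mathbf n}{\mathbf n'}|\leq \sin\theta'+\tfrac{\tau\eta}2+\eta(1-\tau)<w(\theta').
\]
Multiplying by $w(\theta)/|u|=\sin(u,\ell)$, we get
\begin{equation}
\label{eq:contract}
w(\theta)\sin(u,\ell')<w(\theta')\sin(u,\ell).
\end{equation}
For outgoing $u$, this is the inequality in (i), with $<$ in place of $\leq\lambda$. For a threshold $u$, it is the inequality in (ii), with the roles of $\ell$ and $\ell'$ exchanged.

These are finitely many strict inequalities, so they survive a small perturbation of the directions, with the weights unchanged. We perturb the $u_\theta$ with $\theta<\frac\pi2$ to rational directions, and extend this using the reflections in $\ell$ and in its perpendicular. The direction $u_{\pi/2}$ is rational already. We call the resulting directions \emph{main}.

\smallskip
\noindent\textbf{Step 2: the extra directions.} Let $\kappa>0$ be smaller than each non-zero angle between a line and a line or a main direction in the same plane. For each $\ell$ we add, symmetrically, a rational threshold at a positive angle $<\frac\kappa3$ from $\ell$, and a rational outgoing direction at a yet smaller positive angle from $\ell$. We call them \emph{extra}. They have slopes $c_1,c_m$ and $a_0,a_m$, where $m=N+2$. Part~(iii) holds by the choice of $\kappa$.

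A main outgoing direction $u$ for $\ell$ is either parallel to $\ell'$, in which case (i) is trivial, or has $\ell'$-slope in $(c'_1,c'_m)$. So the extra directions do not affect what we proved in Step~1.

An extra outgoing direction for $\ell$ is not a threshold for $\ell'$, and its $\ell'$-slope lies in $I'_i$ with $0<i<m$. An extra threshold for $\ell'$ is not outgoing for $\ell$. Since $\delta<\varphi$, it lies between two consecutive main outgoing directions for $\ell$. Thus in both cases the weight on the right-hand side of the required inequality is that of a main direction. The strict inequality then holds once we choose the remaining weights $w_0=w_m$ and $w_1^*=w_m^*$ small enough. Having finitely many strict inequalities, we can choose $\lambda<1$.
\end{proof}

In each plane, the directions of the lines, the outgoing directions and the thresholds cut the space of vectors into the \emph{cones} of a rational fan. By Proposition~\ref{prop:dir}(iii), a direction of a line $\ell$ and an adjacent extra outgoing direction for $\ell$ bound a cone of the fan. We call such a cone \emph{thin}. Exactly one of its rays is the direction of a line. We order the two rays of each cone $G$-invariantly, so that in each thin cone the direction of the line comes first.

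The lengths of the non-zero rational vectors along a line form a coset of $\Q_{>0}$ in $\R_{>0}$. The two sides of a strip give the same coset. Choose one number in each coset that occurs. Then choose, $G$-invariantly, a rational \emph{generator} of each ray of each fan, so that the generators along lines have the chosen lengths. In particular, the generators along the two sides of a strip have equal lengths.

Let $v=\alpha r+\beta r'$, where $r,r'$ are the first and the second generator of a cone, and $\alpha,\beta\geq 0$. We put $\|v\|=\alpha+\beta$. The path $[z,z+v]$ starts at $z$, moves with velocity $r$ for time $\alpha$, and then with velocity $r'$ for time $\beta$. These definitions agree on the common ray of two cones. Consequently, $\|v\|$ is a Lipschitz function of $v$, and so is the position of $[z,z+v]$ at a given time, uniformly in that time. Along each line, $\|\cdot\|$ is a constant multiple of the Euclidean length, with the same constant on both sides of a strip.

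\section{Refraction}
\label{sec:refr}

Let $x,y$ be arbitrary points of planes, with gallery $F_0,\ldots,F_n$. For $1\leq k\leq n$ we define a multivalued function $\rho_k$ on $[-1,1]$ by
\[
\rho_k(s)=\begin{cases}
\{a_j\}, & \text{for } s\in I_j,\\
[a_{j-1},a_j], & \text{for } s=c_j.
\end{cases}
\]
Here $c_j$ and $I_j$ are those of $\ell_k^-$, and the $a_j$ are those of $\ell_k^+$. The graph of $\rho_k$ is closed and symmetric about the origin.

\begin{defin}
\label{def:refr}
Consider \emph{crossing points} $q_k\in\ell_k$, for $1\leq k\leq n$. Let $q_0=x$ and $q_{n+1}=y$, and let $v_k=q_{k+1}-q_k$, a vector in $F_k$. The sequence $(q_k)$ is \emph{refracted} if there are vectors $\xi_k$ supporting $v_k$, for $0\leq k\leq n$, such that
\[
\ip{\xi_k}{e_k}\in\rho_k\big(\ip{\xi_{k-1}}{e_k}\big)\qquad\text{for }1\leq k\leq n.
\]
\end{defin}

Let $\nu_k$ be the number of corners among $F_1,\ldots,F_{k-1}$, and let $\nu_k^*$ be the number of corners among $F_k,\ldots,F_{n-1}$. The goal of this section is the following.

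\begin{prop}
\label{prop:refr}
There is a unique refracted sequence $(q_k)$ from $x$ to $y$. Moreover, there is a constant $C$, independent of the gallery, such that for all $x'\in F_0$ and $y'\in F_n$ the refracted sequence $(q'_k)$ from $x'$ to $y'$ satisfies
\begin{enumerate}[(i)]
\item $|q_k-q_k'|\leq C\big(\lambda^{\nu_k}|x-x'|+\lambda^{\nu^*_k}|y-y'|\big)$ for $1\leq k\leq n$, and
\item $\sum_{k=0}^n|v_k-v'_k|\leq C\big(|x-x'|+|y-y'|\big)$.
\end{enumerate}
\end{prop}

We first determine how the refracted sequences issuing from $x$ cross each line. We order $\ell_k$ using $e_k$, and we orient the two lines of each straight plane in the same way.

\begin{lemma}
\label{lem:front}
The refracted sequence from $x$ to $y$ exists and is unique. Moreover, there are \emph{breakpoints} $b_{k,1}\leq\cdots\leq b_{k,m}$ on each $\ell_k$, independent of $y$, with the following properties. Put $b_{k,0}=-\infty$ and $b_{k,m+1}=\infty$, and call the open interval $(b_{k,j},b_{k,j+1})$ the $j$th \emph{cell}.
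\begin{enumerate}[(i)]
\item $b_{k,i}$ is the unique $z\in\ell_k^-$ for which the refracted sequence from $x$ to $z$ admits a choice of $\xi_{k-1}$ with $\ip{\xi_{k-1}}{e_k}=c_i$.
\item $b_{1,i}$ is the projection of $x$ along a threshold for $\ell_1^-$. If $F_k$ is straight, then $b_{k+1,i}$ is the projection of $b_{k,i}$ along a direction of slope $c_i$. If $F_k$ is a corner, then $b_{k+1,i}$ is the apex, or the projection of $b_{k,j}$ along a direction $u$, where $u,i,j$ are as in Proposition~\ref{prop:dir}(ii) for $\ell=\ell_k^+$ and $\ell'=\ell_{k+1}^-$.
\item If $q_k$ lies in the $j$th cell, then $v_k$ is zero or has $\ell_k$-slope $a_j$.
\item If $k<n$ and $v_k\neq 0$, then $q_{k+1}$ lies in the $i$th cell if the $\ell_{k+1}$-slope of $v_k$ lies in $I_i$, and $q_{k+1}=b_{k+1,i}$ if that slope is $c_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct inductively convex functions $g_k$ on $F_k$, starting with $g_0(z)=|z-x|$, such that:
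\begin{itemize}
\item[($*$)] for each $z\in F_k$ there is a unique refracted sequence from $x$ to $z$, and the possible choices of its last vector $\xi_k$ form the set $\partial g_k(z)$.
\end{itemize}
This is clear for $k=0$. Suppose that we have $g_{k-1}$, and let $h$ be its restriction to $\ell_k$. We claim that for each $i$ there is a unique $b_{k,i}\in\ell_k$ with $c_i\in\partial h(b_{k,i})$.

For $k=1$ this is clear, and $b_{1,i}$ is as in (ii). For $k>1$, the function $g_{k-1}$ will have been obtained as in Lemma~\ref{lem:convex}, from a function $f_{k-1}$ on $\ell_{k-1}$ with breaks at the $b_{k-1,j}$, whose subgradients fill the interval $[a_0,a_m]$. Let $\Phi_{k-1}$ be the associated map. Let $\xi=\pm a_me_k$ if $F_{k-1}$ is straight, and $\xi=\pm e_k$ if it is a corner. In both cases $\ip\xi{e_{k-1}}\in[a_0,a_m]$, in the second one by Proposition~\ref{prop:dir}(iii). By Lemma~\ref{lem:convex}, $\xi$ is then a subgradient of $g_{k-1}$ at a point of $\ell_{k-1}$. Thus the derivative of $h$ exceeds $c_m$ near $\infty$, and is less than $c_1$ near $-\infty$. So a point $z\in \ell_k$ with $c_i\in\partial h(z)$ exists.

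If $\ell_{k-1}^+=\ell_k^-$, then $h=f_{k-1}$, and the only such point is $b_{k-1,i}$. Otherwise, consider such a $z$ outside $\ell_{k-1}$. By Lemma~\ref{lem:convex} and \eqref{eq:restr}, the vector $u=z-\Phi_{k-1}(z)$ has $\ell_k$-slope $c_i$. Its $\ell_{k-1}$-slope lies in some $(a_{j-1},a_j)$, where $j=i$ if $F_{k-1}$ is straight. This slope is a subgradient of $f_{k-1}$ at $\Phi_{k-1}(z)$, and so $\Phi_{k-1}(z)=b_{k-1,j}$. This leaves finitely many possibilities for $z$. Since the points $z$ with $c_i\in\partial h(z)$ form an interval, the claim follows, and so does (ii).

Let $f_k$ be a convex function on $\ell_k$ with derivative $a_j$ on the $j$th cell, for each $j$. Then $\partial f_k(q)=\rho_k(\partial h(q))$ for all $q\in\ell_k$. Let $g_k$ and $\Phi_k$ be given by Lemma~\ref{lem:convex} for $f=f_k$. By ($*$) for $k-1$ and \eqref{eq:restr}, there is a refracted sequence from $x$ to $z\in F_k$ with $q_k=q$ and $\xi_k=\xi$ if and only if $\xi$ supports $z-q$ and $\ip\xi{e_k}\in\partial f_k(q)$. By Lemma~\ref{lem:convex}, this means that $q=\Phi_k(z)$ and $\xi\in\partial g_k(z)$. This proves ($*$) for $k$.

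Parts (i) and (iii) follow from the construction. For (iv), note that $v_k\neq0$ implies $\partial g_k(q_{k+1})=\{v_k/|v_k|\}$.
\end{proof}

\begin{rem}
\label{rem:chain}
By Lemma~\ref{lem:front}(iii), each $q_k$ is a breakpoint or the projection of $q_{k+1}$ along an outgoing direction. Together with Lemma~\ref{lem:front}(ii), this shows that each breakpoint and each crossing point is obtained from $x$, $y$ or an apex by a sequence of projections along rays of the fans, passing through each plane at most twice.
\end{rem}

\begin{proof}[Proof of Proposition~\ref{prop:refr}]
Move the endpoints from $x,y$ to $x',y'$ at constant velocities $\dot x,\dot y$ in unit time. By Remark~\ref{rem:chain}, each $q_k$ and each $b_{k,i}$ agrees at every moment with one of finitely many affine functions of time. In particular, these points stay in a compact set. They are the unique solutions of closed conditions, by Definition~\ref{def:refr} and Lemma~\ref{lem:front}(i), so they move continuously. Hence they are piecewise affine. It thus suffices to bound the derivatives on each of finitely many open time intervals, on which all these points are affine, and on which the alternatives in Lemma~\ref{lem:front} and the vanishing of the $v_k$ do not change.

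By Lemma~\ref{lem:front}(ii), Proposition~\ref{prop:dir}(ii) and induction on $k$, we have
\begin{equation}
\label{eq:forward}
w_i^*|\dot b_{k,i}|\leq C_0\lambda^{\nu_k}|\dot x|,
\end{equation}
where $C_0$ bounds the Lipschitz constants of the projections along the rays of the fans, multiplied by the weights. Next, we claim that if $q_k$ lies in the $j$th cell, then
\begin{equation}
\label{eq:backward}
w_j|\dot q_k|\leq C_0\lambda^{\nu^*_k}|\dot y|.
\end{equation}
For $k=n$ this holds since $q_n$ is a projection of $y$. Let $k<n$, and assume the claim for $k+1$. If $F_k$ is straight, then $v_k$ is constant and $q_{k+1}$ lies in the $j$th cell, so the claim follows. If $F_k$ is a corner and $v_k=0$, then $q_k$ is the apex and $\dot q_k=0$. Finally, suppose that $F_k$ is a corner and $v_k\neq0$. Then $v_k$ has $\ell_k$-slope $a_j$, and $q_k$ is the projection of $q_{k+1}$ along this fixed direction. By Lemma~\ref{lem:front}(iv) and Proposition~\ref{prop:dir}(i), the point $q_{k+1}$ lies in a cell, say the $i$th, and $w_j|\dot q_k|\leq\lambda w_i|\dot q_{k+1}|$. This justifies the claim. Inequalities \eqref{eq:forward} and \eqref{eq:backward} give (i).

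For (ii), consider a maximal sequence of consecutive straight planes, and let $F_k$ be one of them. If $q_k$ lies in a cell, then $v_k$ is constant and $q_{k+1}$ also lies in a cell. If $q_{k+1}$ is a breakpoint, then $v_k$ is zero or a threshold vector joining two fixed parallel lines, so it is constant as well. Thus $\dot v_k\neq 0$ for at most one plane of the sequence. We estimate $|\dot v_k|\leq|\dot q_k|+|\dot q_{k+1}|$ for these exceptional planes, for the corners, and for $k=0,n$. Each value of $\nu_k$ or $\nu^*_k$ then occurs a bounded number of times. Summing the geometric series gives (ii).
\end{proof}

The \emph{refracted path} $\sigma(x,y)$ is the concatenation of the paths $[q_k,q_{k+1}]$ in the planes $F_k$, and of the segments crossing the strips at the points $q_k$, each traversed in time $1$. Its duration is
\[
T(x,y)=n+\sum_{k=0}^n\|v_k\|.
\]
Restricting the $\xi_k$ shows that the subpath of $\sigma(x,y)$ between any two of the points $x$, $y$ and $q_k\in\ell_k^+$ is again a refracted path.

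\begin{cor}
\label{cor:lip}
There is a constant $C$ such that, for $x'\in F_0$, $y'\in F_n$ and $\Delta=|x-x'|+|y-y'|$, the durations of $\sigma(x,y)$ and $\sigma(x',y')$, and the times at which they reach any given strip, differ by at most $C\Delta$. Furthermore, these paths $C(\Delta+1)$-fellow travel.
\end{cor}

\begin{proof}
The first assertion follows from Proposition~\ref{prop:refr}(ii), since $\|\cdot\|$ is Lipschitz. By Proposition~\ref{prop:refr}(i), the paths $[q_k,q_{k+1}]$ and $[q'_k,q'_{k+1}]$ fellow travel with a constant proportional to $\Delta$. Since all speeds are bounded, the second assertion follows from the first.
\end{proof}

\section{Markings}
\label{sec:mark}

From now on $x,y$ are integer points. Let $J$ be the number of corners of their gallery. If $F_k$ is the $i$th corner, then we write $L_i=\ell_k^+$, and we denote by $z_i\in L_i$ the crossing point $q_k$ of $\sigma(x,y)$. A \emph{marking} is a sequence $p$ of integer points $p_i\in L_i$, for $1\leq i\leq J$. Its \emph{error} is $\max_i\|p_i-z_i\|$, or $0$ if $J=0$. We put $p_i=z_i=x$ for $i\leq0$, and $p_i=z_i=y$ for $i>J$.

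For an integer $R\geq 2$, let $Z_i(p)\in L_i$ be the crossing point of $\sigma(p_{i-R},p_{i+R})$. This makes sense also when the $p_i$ are not integer, and we have $Z_i(z)=z_i$. By Proposition~\ref{prop:refr}(i), we can fix $R$, independent of the gallery, so that for all sequences $p,p'$ we have
\begin{equation}
\label{eq:window}
\|Z_i(p)-Z_i(p')\|\leq\tfrac18\big(\|p_{i-R}-p'_{i-R}\|+\|p_{i+R}-p'_{i+R}\|\big).
\end{equation}
By Corollary~\ref{cor:lip}, we can fix a positive integer $M$ with
\begin{equation}
\label{eq:time}
|T(p_i,p_{i+1})-T(p'_i,p'_{i+1})|\leq\tfrac M3\big(\|p_i-p'_i\|+\|p_{i+1}-p'_{i+1}\|\big).
\end{equation}

\begin{defin}
\label{def:mark}
The \emph{defects} of a marking $p$ are the numbers $D_i(p)=\|p_i-Z_i(p)\|$, for $1\leq i\leq J$. The path $\gamma(p)$ is the concatenation of the paths $\sigma(p_i,p_{i+1})$, for $0\leq i\leq J$, with a pause of length $MD_i(p)$ at each $p_i$, for $1\leq i\leq J$. Let $T_i(p)$ be the time at which it arrives at $p_i$, and let
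\[
T(p)=T_{J+1}(p)=\sum_{i=0}^JT(p_i,p_{i+1})+M\sum_{i=1}^JD_i(p)
\]
be its duration. The marking $p$ and the path $\gamma(p)$ are \emph{optimal} if $T(p)$ is minimal among all the markings for $x,y$.
\end{defin}

The optimal paths will be our normal forms. Their family is $G$-invariant. Let $K_0$ bound the $\|\cdot\|$-distance between consecutive integer points on all the lines.

\begin{prop}
\label{prop:opt}
Optimal markings exist, and each of them has error at most $2K_0$.
\end{prop}

\begin{proof}
There are finitely many markings of error at most $2K_0$. It thus suffices to find, for any other marking $p$, a marking $p'$ of error at most $2K_0$ with $T(p')<T(p)$.

If $\|p_i-z_i\|\leq 2K_0$, then let $p'_i=p_i$. Otherwise, let $p'_i$ be an integer point between $z_i$ and $p_i$ with $K_0\leq\|p_i'-z_i\|\leq 2K_0$. Let $\varepsilon_i=\|p_i-p'_i\|$, so that $\sum\varepsilon_i>0$. By \eqref{eq:window} we have $\|Z_i(p')-z_i\|\leq\frac{K_0}2$. Hence $p'_i$ lies between $Z_i(p')$ and $p_i$, and so, by \eqref{eq:window} again,
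\[
D_i(p')+\varepsilon_i=\|p_i-Z_i(p')\|\leq D_i(p)+\tfrac18(\varepsilon_{i-R}+\varepsilon_{i+R}).
\]
Summing over $i$, we get $\sum D_i(p')\leq\sum D_i(p)-\frac34\sum\varepsilon_i$. Together with \eqref{eq:time}, this gives
\[
T(p')\leq T(p)+\big(\tfrac23-\tfrac34\big)M\sum\varepsilon_i<T(p).\qedhere
\]
\end{proof}

\begin{rem}
\label{rem:close}
By \eqref{eq:window}, a marking of error at most $K$ has defects at most $\frac54K$, and a marking with defects at most $K$ has error at most $\frac43K$. Suppose that $p$ has error at most $K$. By Proposition~\ref{prop:refr}(i), all the crossing points of $\gamma(p)$, and of the paths $\sigma(p_{i-R},p_{i+R})$, are close to those of $\sigma(x,y)$, with a bound depending only on $K$. By Corollary~\ref{cor:lip}, the subpath of $\gamma(p)$ between $p_i$ and $p_j$ fellow travels $\sigma(z_i,z_j)$, with a constant depending only on $K$ and $j-i$.
\end{rem}

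\begin{lemma}
\label{lem:splice}
For each $K$ there is $C$ with the following property. Let $p,p'$ be markings for $x,y$ of error at most $K$. Let $1\leq i\leq J$, and let $p''$ agree with $p'$ at the indices $\leq i$ and with $p$ at the indices $>i$. Then $|T_j(p'')-T_j(p')|\leq C$ for $j\leq i$, and
\[
\big|T_j(p'')-T_j(p)+T_i(p)-T_i(p')\big|\leq C\qquad\text{for }i\leq j\leq J+1.
\]
\end{lemma}

\begin{proof}
The terms $T(p''_j,p''_{j+1})$ and $MD_j(p'')$ equal the corresponding terms for $p'$ if $j\leq i-R$, and those for $p$ if $j>i+R$. Each of the remaining terms differs from both of the corresponding terms by an amount bounded in terms of $K$, by \eqref{eq:time} and Remark~\ref{rem:close}.
\end{proof}

\section{Regularity}
\label{sec:reg}

We first realise the paths $\gamma(p)$ as edge-paths in a graph. For a line $\ell$ with an integer point $o$, let $P_Q(\ell)=\{q\in\ell : Q\|q-o\|\in\Z\}$. We only consider integers $Q$ so divisible that this set does not depend on $o$.

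\begin{lemma}
\label{lem:grid}
There is $Q$ such that, for any integer points whose gallery has at most $2R$ corners, the crossing points of their refracted path lie in the sets $P_Q(\ell_k)$.
\end{lemma}

\begin{proof}
The projection to a line along a transverse ray of the fan is rational. So there is $Q_0$ such that all these projections send the integer points into the sets $P_{Q_0}$. In particular, these sets contain the apexes. Let $Q$ be a multiple of $Q_0$. The identification of the two sides of a strip, and the projections between parallel lines, preserve $\|\cdot\|$ and send some integer point into $P_{Q_0}$. Thus they preserve $P_Q$. There is also $Q_1$, independent of $Q$, such that the projections between non-parallel lines send $P_Q$ into $P_{QQ_1}$. By Remark~\ref{rem:chain}, we can take $Q=Q_0Q_1^{4R}$.
\end{proof}

We fix this $Q$, and call the points of the sets $P_Q(\ell)$ \emph{grid points}. Choose a multiple $E$ of $Q$ such that the difference of any two grid or integer points in a common plane has the form $(\alpha r+\beta r')/E$, where $r,r'$ are the generators of a cone and $\alpha,\beta$ are non-negative integers.

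Let $Y$ be the following directed graph. In each plane, take as vertices the translates of the integer points by the integer combinations of the vectors $r/E$, where $r$ ranges over the generators. At each such vertex $z$ put a loop, and an edge to each $z+r/E$. For each strip, join each pair of facing grid points by two directed paths of length $E$, one in each direction. The group $G$ acts on $Y$ freely, with finite quotient. Let $A$ be the set of orbits of edges, so that each edge-path has a \emph{label}, which is a word over $A$.

By Lemma~\ref{lem:grid}, all defects lie in $\frac1Q\Z$, and each $\gamma(p)$ is an edge-path of $Y$, in which every edge is traversed in time $\frac1E$ and the pauses are spent on loops.

\begin{prop}
\label{prop:reg}
The labels of the optimal paths form a regular language.
\end{prop}

The proof uses the idea behind the falsification by fellow traveller property of Neumann and Shapiro \cite{NS}: an automaton can detect that a path is not optimal if there is a better one nearby. We need some terminology.

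A \emph{broken path} joins two integer points by following their gallery. It consists of paths $[q_k,q_{k+1}]$, where the $q_k$ are arbitrary grid points, of the crossings of the strips, and of pauses made upon entering the corners. Let $v=(\alpha r+\beta r')/E$ be as above. The \emph{$K$-type} of $v$ records the smallest face of the fan containing $v$, the numbers $\min\{\alpha,K\}$ and $\min\{\beta,K\}$, and the residues of $\alpha$ and $\beta$ modulo $K$. The \emph{$K$-signature} of a broken path lists, in order, the $K$-types of its vectors $v_k$, the orbits of its crossings, and the lengths of its pauses. A family of broken paths with bounded pauses is \emph{recognisable} if, for some $K$, membership in it is decided by a finite automaton reading the $K$-signature.

The labels of a recognisable family form a regular language. Indeed, an automaton reading the label of an edge-path can check that it has the required form in each plane, and can compute its signature along the way. It can also check that the path follows a gallery. Namely, two consecutive crossings lie in the same strip if and only if they use the same end of the same cylinder, and the vector between them is parallel to that end and has the appropriate residue. Note that the orbits of the crossings tell which planes are corners, and which crossing points are integer.

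A \emph{perturbation} of a broken path is a broken path with the same endpoints. Its \emph{offsets} are the displacements of the crossing points along the lines $\ell_k$.

\begin{lemma}
\label{lem:pert}
For all $K$ and $B$ there is $K'$ with the following property. The $K'$-type of $v_k$, the orbits of the two adjacent crossings, and the offsets at $\ell_k,\ell_{k+1}$, if they are at most $B$, determine the orbits of the perturbed crossings, the $K$-type of the perturbed vector $v'_k$, and the difference $\|v'_k\|-\|v_k\|$.
\end{lemma}

\begin{proof}
The assertion about the crossings is clear. We have $v_k'=v_k+u$, where $u$ is determined by the offsets and ranges over a finite set. Write $v_k=(\alpha r+\beta r')/E$. If both $\alpha$ and $\beta$ exceed a constant $K_1$ depending on $B$, then $v'_k$ lies in the same cone, and its coordinates differ from $\alpha,\beta$ by amounts determined by $u$. Suppose that, say, $\beta\leq K_1$, and that $\alpha$ exceeds a larger constant $K_2$. Then $v_k'$ lies in a cone adjacent to $r$, determined by $\beta$ and $u$. Its coordinates are $\alpha+\alpha_0$ and $\beta_0$, with $\alpha_0,\beta_0$ also determined by $\beta$ and $u$. There remain finitely many $v_k$. So any sufficiently large multiple $K'$ of $K$ works.
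\end{proof}

Thus a nondeterministic automaton reading the signature of a broken path can guess a perturbation with bounded offsets and pauses, and run another automaton on the signature of this perturbation. It can also store the difference of the elapsed times, as long as this difference is bounded at the crossings.

\begin{lemma}
\label{lem:AK}
For each $K$, the family $\mathcal A_K$ of the paths $\gamma(p)$, over all markings $p$ with defects at most $K$, is recognisable.
\end{lemma}

\begin{proof}
First, an automaton can check whether a sequence of crossing points is refracted. Orient each cylinder once and for all. Let $S_k$ be the set of the values of $\ip{\xi_k}{e_k}$ that the conditions of Definition~\ref{def:refr} allow, given $v_0,\ldots,v_{k-1}$. It is empty or an interval, possibly degenerate, with endpoints among the $a_j$. If $v_k\neq0$, then $\xi_k=v_k/|v_k|$. Since all outgoing directions and thresholds are rays of the fan, the face containing $v_k$ then determines whether $\ip{\xi_k}{e_k}\in S_k$, and it determines $S_{k+1}$. If $v_k=0$, then
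\[
S_{k+1}=\rho_{k+1}\big(\{\ip\xi{e_{k+1}} : |\xi|\leq1,\ \ip\xi{e_k}\in S_k\}\big).
\]
So it suffices to store $S_k$, which takes finitely many values.

Given a broken path with pauses at most $MK$, we check that the points $p_i$ at which it enters the corners are integer, and that it is refracted between $p_i$ and $p_{i+1}$. It remains to check that the pause at $p_i$ equals $MD_i(p)$. We ask for a refracted perturbation of the subpath between $p_{i-R}$ and $p_{i+R}$, with offsets at most $B$, whose offset at $L_i$ has $\|\cdot\|$-length equal to the pause divided by $M$. By the uniqueness in Proposition~\ref{prop:refr}, if such a perturbation exists, then the pause is correct. Conversely, for paths in $\mathcal A_K$ it does exist, by Lemma~\ref{lem:grid} and Remark~\ref{rem:close}, provided that $B$ is large in terms of $K$. At any moment at most $2R+1$ of these tests are in progress, so one finite automaton can run all of them.
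\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
Let $K=3K_0$. By Proposition~\ref{prop:opt} and Remark~\ref{rem:close}, all optimal paths lie in $\mathcal A_K$. We claim that for each $\gamma(p)\in\mathcal A_K$ that is not optimal there is a marking $p''$ of error at most $4K_0$, with $T(p'')<T(p)$, for which all the differences $T_j(p'')-T_j(p)$ are bounded.

Let $p'$ be an optimal marking, and let $\Delta_i=T_i(p)-T_i(p')$. Both $p$ and $p'$ have error at most $4K_0$. Let $C$ be the constant from Lemma~\ref{lem:splice} for this error. Increasing $C$, we have $|\Delta_{i+1}-\Delta_i|\leq C$. The marking that agrees with $p$ up to $i$ and with $p'$ afterwards has duration at most $T(p')+\Delta_i+C$. Since $p'$ is optimal, this gives $\Delta_i\geq-C$.

If $\Delta_i\leq C$ for all $i\leq J$, then we take $p''=p'$. Otherwise, let $i$ be the first index with $\Delta_i>C$, and let $p''$ be as in Lemma~\ref{lem:splice}. Then $T(p'')\leq T(p)-\Delta_i+C<T(p)$. Since $\Delta_i\leq 2C$, we also have $|T_j(p'')-T_j(p)|\leq 3C$ for all $j$. This justifies the claim.

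By Remark~\ref{rem:close}, the path $\gamma(p'')$ lies in $\mathcal A_{5K_0}$ and is a perturbation of $\gamma(p)$ with bounded offsets. By the claim and Corollary~\ref{cor:lip}, the two paths reach each strip at times differing by a bounded amount. By Lemmas~\ref{lem:pert} and~\ref{lem:AK}, the paths in $\mathcal A_K$ that admit a perturbation in $\mathcal A_{5K_0}$ of smaller duration, and satisfying these bounds, form a recognisable family. These are exactly the paths in $\mathcal A_K$ that are not optimal. Since regular languages are closed under differences, the proposition follows.
\end{proof}

\section{Moving the endpoints}
\label{sec:fellow}

Fix a basis of each vertex group. Two integer points are \emph{neighbours} if they face each other across a strip, or if they lie in a common plane and differ by a basis vector. Any two integer points are connected by a sequence of neighbours.

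\begin{prop}
\label{prop:fellow}
There is a constant $C$ with the following property. Suppose that the pairs of integer points $(x,y)$ and $(x',y')$ are equal, or differ by replacing one of the points by a neighbour. Then any optimal paths from $x$ to $y$ and from $x'$ to $y'$ $C$-fellow travel.
\end{prop}

We will need to compare refracted paths in different galleries. This is where we use the extra directions and the thin cones.

\begin{lemma}
\label{lem:facing}
Let $F_0,\ldots,F_n$ be the gallery of $x,y$, where $n\geq1$.
\begin{enumerate}[(i)]
\item If $y\in\ell_n^+$ faces $y'\in\ell_n^-$, then $\sigma(x,y)$ is $\sigma(x,y')$ followed by the crossing of the last strip.
\item If $x\in\ell_1^-$ faces $x'\in\ell_1^+$, then $\sigma(x',y)$ starts by running along $\ell_1^+$ for some time $\alpha\geq0$, and $\sigma(x,y)$ runs alongside it in $\ell_1^-$ for time $\alpha$, crosses the strip, and then follows the rest of $\sigma(x',y)$.
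\end{enumerate}
\end{lemma}

\begin{proof}
For (i), extend the refracted sequence from $x$ to $y'$ by $v_n=0$. Since every vector of length at most $1$ supports $0$, a suitable $\xi_n$ exists.

For (ii), let $v_1,\ldots,v_n$ and $\xi_1,\ldots,\xi_n$ be the vectors of the refracted sequence from $x'$ to $y$. If $\ip{\xi_1}{e_1}\in[a_0,a_m]$, then we put $v_0=0$, and a suitable $\xi_0$ exists. We then have $\alpha=0$.

Otherwise, after possibly reversing $e_1$, we have $\ip{\xi_1}{e_1}>a_m$. Then $v_1=\alpha r+\beta r'$ lies in a thin cone, where $r$ is a positive multiple of $e_1$, and $r'$ has slope $a_m$. (Possibly $v_1=0$.) We put $v_0=\alpha r$ and $\xi_0=e_1$, and we replace $v_1$ by $\beta r'$ and $\xi_1$ by $r'/|r'|$. The condition of Definition~\ref{def:refr} at $\ell_1$ is satisfied.

If $n\geq 2$, then we also need to verify the condition at $\ell_2$. The arc of the unit vectors of $\ell_1$-slope at least $a_m$ contains no threshold for $\ell_2^-$. This follows from Proposition~\ref{prop:dir}(ii) if $F_1$ is a corner, and from $a_0<c_i<a_m$ if it is straight. Thus $\ip\cdot{e_2}$ maps this arc, and hence its convex hull, into a single interval $I_i$. The convex hull contains both the old and the new $\xi_1$, so the value of $\rho_2$ has not changed.

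The new sequence is therefore refracted. The description of $\sigma(x,y)$ follows, since $r$ comes first in the thin cone, and the generators along the two sides of the strip have equal lengths.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fellow}]
Let $p,p'$ be optimal markings for $(x,y)$ and $(x',y')$, and let $\sigma=\sigma(x,y)$ and $\sigma'=\sigma(x',y')$. The two galleries are equal, or one of them is obtained from the other by removing its first or its last plane. So they have the same corners, except that one of them might have one additional corner, first or last. We index the common corners in the same way for both markings.

By Proposition~\ref{prop:refr}, Corollary~\ref{cor:lip} and Lemma~\ref{lem:facing}, the paths $\sigma,\sigma'$ fellow travel with a bounded constant, and they enter each common corner at points and at times that differ by bounded amounts. Cut $\sigma,\sigma',\gamma(p)$ and $\gamma(p')$ where they enter the common corners. Each piece enters at most one further corner. By Proposition~\ref{prop:opt} and Remark~\ref{rem:close}, the pieces of $\gamma(p)$ and $\gamma(p')$ fellow travel the corresponding pieces of $\sigma$ and $\sigma'$, and hence each other, with a bounded constant. It remains to bound $|T_i(p)-T_i(p')|$ at each common corner $i$.

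Let $p''$ be the marking for $(x,y)$ that agrees with $p'$ at the common corners up to and including $i$, and with $p$ at all the other corners. It has bounded error. We compare the terms of the durations, as in Lemma~\ref{lem:splice}. Before the corner $i$, the pieces of $\gamma(p'')$ coincide with those of $\gamma(p')$, except for a bounded number of pieces at the start and near $i$. After the corner $i$, they coincide with those of $\gamma(p)$, except for a bounded number of pieces near $i$. By Remark~\ref{rem:close}, the duration of each exceptional piece differs by a bounded amount from that of the corresponding piece of $\sigma$, and hence from those of $\gamma(p)$ and $\gamma(p')$. Consequently,
\[
T(p'')\leq T_i(p')+\big(T(p)-T_i(p)\big)+C_1,
\]
with $C_1$ bounded. Since $p$ is optimal, we get $T_i(p)\leq T_i(p')+C_1$. The opposite inequality follows by exchanging the two pairs.
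\end{proof}

To finish, we pass from paths to words, as in \'Swi\k atkowski's theory of regular path systems \cite{Sw}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an integer point $o$, and choose representatives of the orbits of the vertices of $Y$, including $o$. Each vertex has a unique expression $gz$, with $g\in G$ and $z$ a representative. Let the orbit of an edge from $gz$ to $g'z'$ represent the element $g^{-1}g'$. Then the label of an edge-path from $o$ to $go$ represents $g$, and the elements represented by its prefixes move $o$ to within a bounded distance of the corresponding points of the path.

Let $\mathcal L$ be the set of the labels of the optimal paths from $o$ to the points of $Go$. By Proposition~\ref{prop:opt}, it satisfies part~(i) of the definition of biautomaticity. Starting and ending in $Go$ is a condition on the first and the last letter, so $\mathcal L$ is regular by Proposition~\ref{prop:reg}.

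Let $g\in G$, and let $s$ be a generator. The pair $(o,gso)$ is obtained from $(o,go)$, and the pair $(o,sgo)$ from $(so,sgo)$, by a bounded number of replacements of a point by a neighbour. The family of the optimal paths is $G$-invariant, and $g\mapsto go$ is a quasi-isometry from $G$ to $X$. Thus Proposition~\ref{prop:fellow} gives parts~(ii) and~(iii).
\end{proof}

\end{document}
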